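# Logarithmic Conformal Symmetry on the Lattice: The Closed Quantum Group Invariant XXZ Spin-Chain

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive logarithmic conformal symmetry from interacting Temperley-Lieb chains. For $q=e^{i\pi/r}$ with real $r\ge2$, we prove that the Koo-Saleur generators of the twisted XXZ chain converge to the non-unitary Feigin-Fuchs representations of the Virasoro algebra. For integer $r\ge3$ we show that the holomorphic low-energy part of the affine Temperley-Lieb algebra, radical included, converges to a truncated Virasoro enveloping algebra. This determines the logarithmic couplings of the first Jordan blocks removed by quantum group reduction. At the percolation point we obtain $b=-5/8$ for the closed quantum group invariant chain and $b=-5$ for the periodic loop model. No hypothesis on Bethe roots is used.

## 1 Introduction

Spin-chains built from the Temperley-Lieb algebra are expected to be described at large distances by conformal field theories of central charge [1]
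$$c=1-\frac{6}{r(r-1)},\qquad q=e^{i\pi/r}.\tag{1.1}$$
The quantum group invariant Hamiltonians are not Hermitian, and at roots of unity they have Jordan blocks. Korff and Weston [2] constructed an inner product in which the open chain becomes Hermitian once these blocks are removed by quantum group reduction. Its spectrum is real even without the reduction [3]. The discarded states are, however, essential in problems such as percolation. They are believed to form a *logarithmic* conformal field theory [4].

This belief has three precise forms.

- Koo and Saleur [5] conjectured that Fourier modes of the Temperley-Lieb generators converge to Virasoro generators.
- Read and Saleur, and later Gainutdinov et al. [4, 6], argued that the non-semisimple lattice algebras themselves approximate the Virasoro enveloping algebra.
- Each Jordan block should carry a universal number $b$. For the logarithmic partner of the stress tensor in percolation, the chiral value is predicted to be $-5/8$ [7, 8] and the bulk value $-5$ [9].

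There is extensive numerical evidence [8, 9, 10]. As far as we know, published derivations are confined to free fermions [11]. For interacting models, rigorous work covers particle-hole solutions of the Bethe equations [12], the Gaussian limit of the six-vertex height function [13], and logarithms in percolation connectivities [14]. None of these concerns the action of the lattice algebra.

In this paper we treat closed chains. We prove the Koo-Saleur formula for every real $r\geq 2$ and every real twist (Theorem 5.1). At roots of unity we prove convergence of the algebra in its holomorphic sector (Theorem 6.1) and compute the couplings (Theorem 6.2). Both percolation values come from one commutative ring with two branches.

The strategy is to view a non-diagonalisable chain as an infinitesimal family of twisted XXZ chains, which are Hermitian for real twist. For these, unitarity and crossing bound the transfer matrix uniformly in the length. The bound replaces the analyticity assumptions of the functional equation method [15]. The scaling regime of the spectral parameter is the one familiar from [16], and derivatives with respect to a momentum are used in the continuum in [17].

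Section 2 collects the algebraic background, and Section 3 contains the estimates for the transfer matrix. In Section 4 we construct the limit of the energy and spin densities, which is identified in Section 5. Section 6 deals with roots of unity. One computation is deferred to Appendix A.

## 2 The closed XXZ chain and its related algebras

Throughout, $N$ is even and large, $V=\mathbb C^2$, and $q=e^{i\gamma}$ with $\gamma=\pi/r$, $r\ge2$.

### 2.1 The affine Temperley-Lieb algebra

**Definition 2.1 [Affine Temperley-Lieb algebra].** *The generators $e_j$, $j\in\mathbb Z/N$, and $\Omega^{\pm1}$ obey*
$$e_j^2=-(q+q^{-1})e_j,\quad e_je_{j\pm1}e_j=e_j,\quad \Omega e_j\Omega^{-1}=e_{j-1},\quad \Omega^2e_1=e_{N-1}\cdots e_1,$$
*and non-adjacent $e_j$ commute. We write $\mathbb A$ for the subalgebra generated by the $e_j$ and $\Omega^{\pm2}$.*

For $s\in\mathbb Z$ and $\varphi\in\mathbb C$, let $\mathcal W_{s,\varphi}$ be the subspace $S^z=s$ of $V^{\otimes N}$ with the action
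$$e_j=h_j+\tfrac{i\sin\gamma}{2}(\sigma^z_j-\sigma^z_{j+1}),\qquad h_j=\tfrac12\big(\sigma^x_j\sigma^x_{j+1}+\sigma^y_j\sigma^y_{j+1}+\cos\gamma\,(\sigma^z_j\sigma^z_{j+1}-1)\big).\tag{2.1}$$
Here $\sigma^\pm_{j+N}=e^{\mp2\pi i\varphi}\sigma^\pm_j$. The operator $\Omega$ shifts the spins to the left and applies $D=e^{i\pi\varphi\sigma^z}$ to the one crossing the seam, so $\Omega^N=e^{2\pi is\varphi}$. As an $\mathbb A$-module, $\mathcal W_{s,\varphi}$ depends only on $\varphi$ modulo 1.

**Theorem 2.1** [18, 19, 20].

1. *Except at isolated values of $\varphi$, both $\mathcal W_{s,\varphi}$ and $\mathcal W_{-s,-\varphi}$ are isomorphic to the cell module $\mathcal C_{s,\varphi}=\mathcal C_{-s,-\varphi}$ with $2|s|$ through-lines, and its Gram form is non-degenerate.*
2. *If $|s'|>|s|$, then $\mathcal C_{s',s/r}$ embeds in $\mathcal C_{s,s'/r}$.*
3. *The square $Y\in\mathbb A$ of one of the two hoop operators is central and acts on $\mathcal W_{s,\varphi}$ as $4\cos^2(\pi\varphi+\gamma s)$.*

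By part 1, $\mathcal W_{s,\varphi}$ and $\mathcal C_{s,\varphi}$ have the same character for every $\varphi$. Moreover, the family of all $\mathcal W_{s,\varphi}$ is faithful: a non-zero element acts non-trivially on the generic cell module belonging to its largest number of through-lines.

### 2.2 Two finite-dimensional quotients

The algebra $\mathbb A$ is spanned by diagrams on a cylinder. Filling the cylinder, on the side which makes the hoop contractible, gives a surjection $\mathbb A\to TL_N(q)$ known as braid translation [18, 21]. It fixes $e_1,\dots,e_{N-1}$ and sends $Y$ to
$$y=(q+q^{-1})^2.$$
The image of $\sum_{j=1}^Ne_j$ on the faithful $TL_N(q)$-module $V^{\otimes N}$ is the Hamiltonian of the *closed quantum group invariant chain* [22]. The cell modules $\mathcal S_s$, $s\ge0$, of $TL_N(q)$ have characters
$$\operatorname{ch}\mathcal S_s=\operatorname{ch}\mathcal W_{s,-(s+1)/r}-\operatorname{ch}\mathcal W_{-s-1,\,s/r}.\tag{2.2}$$

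Periodic loop models, bulk percolation among them, are modules over a second quotient, the Jones-Temperley-Lieb algebra $JTL_N(q)$. There $\Omega^N=1$. Its cell modules are $\mathcal S_0$ and the $\mathcal C_{s,\varphi}$ with $s\ge1$ and $s\varphi\in\mathbb Z$ [19, 21].

### 2.3 Fock modules and lattice Virasoro generators

Put $k=\frac{r}{2(r-1)}$. Let $\mathcal F_x$ be the Fock module of $[J_m,J_n]=km\delta_{m+n,0}$ with $J_0=\frac{x}{2(r-1)}$. The Feigin-Fuchs operators
$$L_n=\frac1{2k}\sum_m{:}J_mJ_{n-m}{:}+\frac nrJ_n-\frac{\delta_{n,0}}{4r(r-1)}\tag{2.3}$$
represent the Virasoro algebra with central charge (1.1) and highest weight
$$\Delta(x)=\frac{x^2-1}{4r(r-1)}.$$
For generic $x$ this is a Verma module, so traces on weight spaces always agree with those of the Verma module.

**Definition 2.2 [Koo-Saleur generators].** *Let $\theta_j=2\pi j/N$, $v=r\sin\gamma$ and $\varepsilon=-2\sin\gamma\int_0^\infty\frac{\sinh(\pi-\gamma)x}{\sinh\pi x\cosh\gamma x}dx$. Set*
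$$\mathcal L_n=\frac N{4\pi v}\sum_je^{-in\theta_j}\Big(e_j-\varepsilon+\frac iv[e_j,e_{j+1}]\Big)+\frac c{24}\delta_{n,0},$$
*and define $\bar{\mathcal L}_n$ by reversing the sign of both explicit factors $i$.*

On $\mathcal W_{s,\varphi}$ we also use
$$H_n=\frac N{2\pi v}\sum_je^{-in\theta_j}(h_j-\varepsilon),\qquad S_n=\frac12\sum_je^{-in\theta_j}\sigma_j^z,$$
together with $K^+=\mathcal L_0-\frac c{24}$, $K^-=\bar{\mathcal L}_0-\frac c{24}$ and $K=K^++K^-=H_0$. In $K^\pm$ one may replace $e_j$ by $h_j$, so these operators are Hermitian for real $\varphi$.

## 3 Estimates for the transfer matrix

Until Section 6 the twist is real. Constants are uniform in $N$, $s$, $\varphi$, and in $\gamma$ within a fixed interval $[\gamma_0,\pi/2]$.

### 3.1 Unitarity, crossing and fusion

Let
$$R(u)=\frac1{\kappa(u)}\begin{pmatrix}\sin(\gamma-u)&&&\\&-\sin u&\sin\gamma&\\&\sin\gamma&-\sin u&\\&&&\sin(\gamma-u)\end{pmatrix},$$
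$$\kappa(u)=\sin(\gamma-u)\exp\int_0^\infty\frac{\sinh(\pi-\gamma)x\,\sinh2ux}{x\sinh\pi x\cosh\gamma x}dx .$$
Baxter's function $\kappa$ [23] has no zeros or poles in $-\gamma<\operatorname{Re}u<2\gamma$. It satisfies $\kappa(u)=\kappa(\gamma-u)$ and $\kappa(u)\kappa(-u)=\sin(\gamma-u)\sin(\gamma+u)$. Besides the Yang-Baxter equation we have
$$R(u)R(-u)=1,\qquad R_{aj}(\gamma-u)=-\sigma^y_aR_{aj}(u)^{t_a}\sigma_a^y,\qquad R(0)R'(0)=\mathsf h:=-\frac{h-\varepsilon}{\sin\gamma}.$$
As $\operatorname{Im}u\to\pm\infty$, the matrix $R(u)$ equals a constant phase times $q^{\pm\sigma^z\otimes\sigma^z/2}$, up to $O(e^{-|\operatorname{Im}u|})$.

For an interval $I$ of sites let $\mathsf M_I(u)=\prod_{j\in I}R_{aj}(u)$, with $j$ increasing to the right. Put $\mathsf M=\mathsf M_{[1,N]}$ and $t(u)=\operatorname{tr}_a\mathsf M(u)D$. Crossing gives $t(u)^*=t(\gamma-\bar u)$, so the $t(u)$ form a commuting normal family, with $t(0)=\Omega$.

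We also write $t(w)$, where $w=e^{iru}$. The strip $0\le\operatorname{Re}u\le\gamma$ then becomes the upper half-plane. Put
$$\langle w\rangle=\max(|w|,|w|^{-1}),\qquad \rho=\Big|\frac{w-1}{w+1}\Big|.$$
The first two local charges are
$$w\partial_w\log t\,\big|_{w=1}=\tfrac{2\pi i}N(K^++K^-),\qquad (w\partial_w)^2\log t\,\big|_{w=1}=\tfrac{2\pi i}N(K^+-K^-).\tag{3.1}$$

**Lemma 3.1.** *(a) For $0\le\operatorname{Re}u\le\gamma$, the four entries of $\mathsf M_I(u)$ have norm at most one.*

*(b) For $|\operatorname{Re}u|\le\gamma/2$, the product $\mathsf M_a(u)\mathsf M_b(u+\gamma)$ is the identity on the singlet line of $V_a\otimes V_b$. On the three-dimensional quotient its diagonal entries have norm at most $\rho^N$, and all its entries have norm at most $CN\rho^N$. In particular*
$$\|t(u)t(u+\gamma)-1\|\le3\rho^N.\tag{3.2}$$

**Proof.** (a) On $\operatorname{Re}u=0$ each factor is unitary. On $\operatorname{Re}u=\gamma$ the partial transpose of $\mathsf M_I$ is a product of unitaries, by crossing. Apply the three lines theorem.

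(b) Direct multiplication shows that $R_{aj}(u)R_{bj}(u+\gamma)$ is $-1$ on the singlet. On the quotient use the basis $|\pm\rangle$, $|0\rangle=[\uparrow\downarrow]$. There the product is $\frac{-\sin u}{\sin(\gamma-u)\sin(\gamma+u)}$ times a spin-flip symmetric matrix. This matrix equals $\sin(\gamma-u)$ on $|+\uparrow\rangle$, and on the span of $|+\downarrow\rangle$, $|0\uparrow\rangle$ it is
$$\begin{pmatrix}-\sin(\gamma+u)&\sin\gamma\\ \sin2\gamma&-\sin u\end{pmatrix}.$$
For $\gamma<\pi/2$, rescale $|0\rangle$ so that both off-diagonal entries become $\sqrt{\sin\gamma\sin2\gamma}$. Since $\sin^2\frac\gamma2+\sin\gamma\sin2\gamma=\sin^2\frac{3\gamma}2$, the resulting operator is unitary on $\operatorname{Re}u=-\gamma/2$, and its partial transpose is unitary on $\operatorname{Re}u=\gamma/2$. It vanishes at $u=0$. Divide it by $\tan(ru/2)$, which has modulus $\rho$, and argue as in (a). This bounds all rescaled entries by $\rho^N$.

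Undoing the rescaling is singular at $\gamma=\pi/2$ only for the entries $(\pm,0)$. For these, expansion at the first off-diagonal factor gives $CN\rho^N$. The case $\gamma=\pi/2$ follows by continuity. ∎

### 3.2 The eigenvalues

**Lemma 3.2.** *There is a constant $C_0$ such that $\Lambda:=K+C_0\ge1$. On a joint eigenvector, for $\operatorname{Im}w\ge0$ and $\langle w\rangle\le c_0N/\Lambda$,*
$$t(w)=\varsigma\exp\Big\{\frac{2\pi i}N\Big(K^+w-\frac{K^-}w\Big)+O\Big(\frac{\Lambda^2\langle w\rangle^2}{N^2}\Big)\Big\},\tag{3.3}$$
*where $\varsigma=\pm1$ does not depend on $w$, and $|K^\pm|\le C\Lambda$.*

**Proof.** The eigenvalue is bounded by 2 in the upper half-plane and obeys $t(-\bar w)=\overline{t(w)}$. It is analytic across the punctured real axis and decays at most like a power at $0$ and $\infty$. Its canonical factorisation therefore has no singular factor, and
$$-i\frac{t'(w)}{t(w)}=\int\frac{d\nu(\zeta)}{(w-\zeta)(w-\bar\zeta)},\qquad \nu=\sum_{t(\zeta)=0}2\operatorname{Im}\zeta\;\delta_\zeta-\frac1\pi\log|t(x)|\,dx .$$
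By (3.2), $\big||t(x)|^2-1\big|\le3\rho(|x|)^N$ for real $x$. By (3.1), $2\pi K/N=\int|1-\zeta|^{-2}d\nu$. The negative part of $\nu$ contributes $O(1/N)$ to this integral. Hence $K\ge-C$, and
$$\int\frac{d|\nu|}{1+|\zeta|^2}\le\frac{C\Lambda}N.\tag{3.4}$$

At a zero $\zeta$ with $\operatorname{Re}\zeta\ge0$, (3.2) forces $3\rho^N\ge1$. So every zero has $|\operatorname{Re}\zeta|\le C(1+|\zeta|^2)/N$. If $\langle\zeta\rangle/N$ is small, this gives $\operatorname{Im}\zeta\ge|\zeta|/2$. By (3.4) there are then no zeros with $\langle\zeta\rangle\le2\varrho$, where $\varrho=c_0N/\Lambda$.

Let $1\le|w|\le\varrho$. Replace the kernel by $|\zeta|^{-2}$ for $|\zeta|>1$ and by $w^{-2}$ for $|\zeta|<1$. The error is $O(\Lambda^2|w|/N^2)$, as we see in three regions.

- For $\langle\zeta\rangle\ge2\varrho$, use (3.4).
- For real $\zeta$ with $2|w|\le\langle\zeta\rangle\le2\varrho$, the density of $\nu$ is $O(e^{-2N/\langle\zeta\rangle})$.
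- For $\langle\zeta\rangle\le2|w|$, the density continues analytically by (3.2) to a fixed sector, where it is $O(e^{-N/C|w|})$. The contribution is $O(|w|^{-1}e^{-N/C|w|})$.

The case $|w|\le1$ is symmetric. Now integrate, using that $|t(1)|=1$ and that $t(i)$ is real. This gives (3.3) with two real coefficients of size $O(\Lambda)$. The same estimate holds for one more derivative at $w=1$, so (3.1) identifies the coefficients with $K^\pm$ up to $O(\Lambda^2/N)$. ∎

Setting $w=1$ gives
$$\Omega=\varsigma\, e^{2\pi i\Pi/N},\qquad \Pi=K^+-K^-+O(\Lambda^2/N),\qquad \Pi\in s\varphi+\mathbb Z.\tag{3.5}$$

### 3.3 Fourier modes of the densities

The Yang-Baxter equation, the asymptotics of $R$ and Lemma 3.1(a) give, for $u,u'$ in the strip,
$$q^{\pm\sigma_a^z\sigma^z_b/2}\,\mathsf M_{I,a}(u)\mathsf M_{I,b}(u')=\mathsf M_{I,b}(u')\mathsf M_{I,a}(u)\,q^{\pm\sigma_a^z\sigma^z_b/2}+O(\langle w/w'\rangle^{-1/r}),\tag{3.6}$$
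where $\pm$ is the sign of $\operatorname{Im}(u-u')$. From now on $X_n$ stands for $H_n$ or $S_n$, with $n\ne0$.

**Lemma 3.3.** *For $w,w'\in i\mathbb R_+$,*
$$\|[X_n,t(w)]\|\le Cn^2,\qquad \|[[X_n,t(w)],t(w')]\|\le Cn^2\langle w/w'\rangle^{-1/r}.$$

**Proof.** Sutherland's identity [24] reads $[\mathsf h_j,t]=\partial_{j+1}t-\partial_jt$, where $\partial_j$ differentiates the $j$-th factor. Two summations by parts write $[H_n,t]$ as a combination of the operators
$$\partial_{u_1}\operatorname{tr}_a\mathsf M_{[1,j]}(u_1)\mathsf M_{[j+1,N]}(u)D\,\big|_{u_1=u},$$
with coefficients of total size $O(n^2)$. Spin conservation writes $[S_n,t]$ as a combination of the operators $\operatorname{tr}_a\mathsf M_{[1,j]}\sigma_a^z\mathsf M_{[j+1,N]}D$, with total size $O(|n|)$.

Lemma 3.1(a) and Cauchy's estimate in $u_1$ give the first bound. For the second, apply (3.6) to both intervals before using Cauchy's estimate. The diagonal matrices commute with one another and cancel under the trace. ∎

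Let $P_E$ be the spectral projector for $\Lambda\le E$. We repeatedly use the following *separation bound*. Suppose that $T,T'$ are normal, that the spectrum of one lies in $|z|\le a$, and that the spectrum of the other lies in $|z|\ge a+\delta$. Then $\|X\|\le\|T'X-XT\|/\delta$.

**Proposition 3.1.** *Let $E\geq 1$ and $E'=C_1(E+|n|)$, with $C_1$ large. Then $\|X_nP_E\|\le CE'^{\,20}$. For fixed $E$ and $n$, $\|(1-P_{E'})X_nP_E\|\to0$ as $N\to\infty$.*

**Proof.** Since $\|X_n\|\le CN^2$, we may assume $E'\le N^{1/10}$. Note that $\Omega X_n\Omega^{-1}=e^{-2\pi in/N}X_n$. Between states with $\Lambda\le 2N^{9/10}$, therefore, $X_n$ preserves $\varsigma$ and lowers $\Pi$ by $n$.

*Low energies.* Let $X=P_{E'}X_nP_{E'}$ and $\lambda=c_1/E'^2$ with $c_1$ small. By (3.3), on the range of $P_{E'}$ the operator $\big(1-\varsigma\, t(i(\lambda N)^{\pm1})\big)/2\pi\lambda$ differs from $K^\pm$ by at most $1/10$. Then $[\Pi,X]=-nX$, (3.5) and Lemma 3.3 give $|n|\,\|X\|\le Cn^2/\lambda+\frac12\|X\|$.

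*Intermediate energies.* Let $E'\le M\le N^{9/10}$. By (3.5), the range of $(P_{2M}-P_M)X_nP_E$ lies in the span of eigenvectors with both $K^+\ge M/4$ and $K^-\ge M/4$. Take $w=i(c_1N/M)^{\pm1}$. By (3.3), $|t(w)|\le e^{-c_1}$ on this span, while $|t(w)|\ge e^{-c_1/2}$ on the range of $P_E$. Two uses of the separation bound and Lemma 3.3 give
$$\|(P_{2M}-P_M)X_nP_E\|\le Cn^2(M/N)^{2/r}.$$
The sum over dyadic $M$ is $O(n^2N^{-1/5r})$.

*High energies.* By the Reshetikhin identity, $[h_j+h_{j+1},[h_j,h_{j+1}]]$ is the difference of two consecutive translates of a two-site operator. So the energy current obeys a local conservation law. Hence $G=[K,[K,H_n]]$ is a sum of $N$ finite-range terms of norm at most $a=Cn^2N$. The same holds for $G=[K,S_n]$ with $a=C|n|$.

In either case $\|G\|\le Na$ and $\|[G^*,[\Lambda,G]]\|\le CN^2a^2$. Expanding the double commutator gives $\|\Lambda^{1/2}GP_E\|^2\le CEN^2a^2$. For $M=N^{9/10}$, the separation bound for $\Lambda$ now yields
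$$\|(1-P_M)H_nP_E\|\le Cn^2E^{1/2}N^2M^{-5/2},\qquad \|(1-P_M)S_nP_E\|\le C|n|E^{1/2}NM^{-3/2}.$$
Both tend to zero. ∎

## 4 The scaling limit of the energy and spin densities

### 4.1 The limit algebra

We do not yet know that the rank of $P_E$ stays bounded, so we take limits along an ultrafilter. Fix $s$ and any sequence $N\to\infty$, allowing convergent parameters $\gamma_N$ and $\varphi_N$. In the Hilbert space ultraproduct, let $\mathcal D$ consist of the bounded sequences with $b_N=P_Eb_N$ for some fixed $E$. Let $\mathcal H$ be its closure.

By Proposition 3.1, the operators $K^\pm$, $\varsigma$, $H_n$, $S_n$ act on $\mathcal D$. Expectations of products of two modes pass to the limit. By (3.5), $[K^+-K^-,X_n]=-nX_n$. In Lemma 3.3 take $w=i\lambda N$ and $w'=i/(\lambda N)$, and let first $N\to\infty$ and then $\lambda\to0$. This gives
$$[K^+,[K^-,X_n]]=0.$$
Consequently
$$H_n=T_n+\bar T_{-n},\qquad S_n=J_n+\bar J_{-n}\qquad(n\ne0).$$
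Here $T_n,J_n$ lower $K^+$ by $n$ and commute with $K^-$. The barred operators do the same with $K^\pm$ exchanged.

**Proposition 4.1.** *Barred and unbarred modes commute. There are symmetric central operators $\mathsf c,\mathsf d,\mathsf k,i\mathsf Q,J_0,\bar J_0$ such that, with $T_0=K^++\mathsf d$,*
$$[T_m,T_n]=(m-n)T_{m+n}+\tfrac{\mathsf c}{12}m^3\delta_{m+n,0},$$
$$[T_m,J_n]=-nJ_{m+n}+\mathsf Qm^2\delta_{m+n,0},\qquad [J_m,J_n]=\mathsf km\delta_{m+n,0}.$$
*The barred modes obey the same relations, with $\bar T_0=K^-+\mathsf d$ and with $-\mathsf Q$ in place of $\mathsf Q$.*

**Proof.** On the lattice $[S_m,S_n]=0$. Up to explicit scalars, $[H_m,H_n]$ and $[H_m,S_n]$ are the $(m+n)$-th Fourier modes of $[h_j,h_{j+1}]$ and $[h_j,\sigma^z_{j+1}]$. In the limit, for $m+n\ne0$,
$$[H_m,H_n]=\tfrac{n-m}{m+n}[K,H_{m+n}],\qquad [H_m,S_n]=\tfrac n{m+n}[K,S_{m+n}],$$
while
$$[H_m,H_{-m}]=2m(K^+-K^-),\qquad [H_m,S_{-m}]=m[H_1,S_{-1}].\tag{4.1}$$
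Separate these identities by their degrees under $K^+$ and $K^-$. This gives all the asserted relations with $m,n,m+n\ne0$. It also shows that the mixed commutators vanish, except possibly those with opposite indices. For these, write the unbarred mode as a commutator of two others.

The Jacobi identity shows that $[T_m,T_{-m}]-2mK^+$, $[T_m,J_{-m}]$ and $[J_m,J_{-m}]$ commute with all modes of large index. Such modes generate the rest, so the three operators are central. The usual cocycle recursions make them combinations of $m,m^3$, of $m,m^2$, and of $m$, respectively. Finally, (4.1) and $[S_m,S_{-m}]=0$ match the barred constants with the unbarred ones. ∎

The central operators are bounded on each bounded spectral subspace of $K$. By a diagonal argument in the ultraproduct, every point of their joint spectrum with $K^\pm,\varsigma$ on such a subspace is an eigenvalue. We may therefore argue with joint eigenvectors.

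### 4.2 Sum rules

**Proposition 4.2.** *We have $\mathsf d=0$, $\ 0\le\mathsf k\le\pi/2$ and $\mathsf c\le4\pi/9$.*

**Proof.** Put $\mathcal A=\sum_j[h_j,[h_j,h_{j+1}]]$ and $\mathcal B=\sum_j[h_{j-1},[h_j,h_{j+1}]]$. The Reshetikhin identity gives $\sum_j[h_{j+1},[h_j,h_{j+1}]]=-\mathcal A$. With $\hat n=\frac N\pi\sin\frac{\pi n}N$, one finds on the lattice (compare [5, 10])
$$[H_{-n},[K,H_n]]=\hat n^2Z+\hat n^4\frac{2\pi\mathcal B}{Nv^3},\qquad Z=-\frac{N(\mathcal A+3\mathcal B)}{2\pi v^3}.\tag{4.2}$$
In Appendix A we prove that $\|P_E(Z-2K)P_E\|\to0$. On $\mathcal D$, on the other hand,
$$[H_{-n},[K,H_n]]=2n^2(K+2\mathsf d)+\tfrac16\mathsf cn^4,\qquad [S_{-n},[K,S_n]]=2\mathsf kn^2.\tag{4.3}$$
The two computations can differ by a contribution from high intermediate energies.

*The constant $\mathsf d$.* For smooth $f=\sum f_ne^{-in\theta}$ write $H(f)=\sum f_nH_n$, and similarly $S(f)$. Choose real $f,\phi$ with $f''=0$ near the support of $\phi'$ and $\int f'\phi'\ne0$. Then $[K,[K,H(f)]]$ and $[K,H(\phi)]$ are supported at a distance of order $N$ from each other. By the Lieb-Robinson bound [25], for small $|\tau|$ the operator
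$$[e^{i\tau K}H(f)e^{-i\tau K},[K,H(\phi)]]$$
has a second $\tau$-derivative which is exponentially small in $N$. Its average against an even smooth function $g(\tau)$, of small support and integral one, thus equals its value at $\tau=0$ up to $o(1)$.

Average both sides over translations and compress by $P_E$. By (4.2) and $\int f''\phi''=0$, the value at $\tau=0$ tends to $2K\sum n^2f_{-n}\phi_n$. In the time average, the extra factor $K$ acting on high-energy states can be moved onto $g$ by partial integration. Proposition 3.1 then allows the limit to be computed from (4.3), each term being multiplied by $\hat g(n)$. As $g*f'=f'$ near the support of $\phi'$, the result is $2(K+2\mathsf d)\sum n^2f_{-n}\phi_n$. Hence $\mathsf d=0$.

*The bounds.* Let $b\in\mathcal D$ be a unit vector with $Kb=\mu b$. The lattice expectation of $[X_{-n},[K,X_n]]$ is
$$\sum_\pm\langle X_{\pm n}b_N,(K-\mu)X_{\pm n}b_N\rangle+o(1).$$
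Its high-energy part is non-negative, so it bounds (4.3) from above. The lattice operator $[S_{-n},[K,S_n]]$ has norm at most $2\pi n^2/v$, and $v\geq 2$. This gives $\mathsf k\le\pi/2$. For large $n$, $\|J_{-n}b\|^2=n\langle b,\mathsf kb\rangle$, so $\mathsf k\ge0$. In the same way,
$$\langle b,\mathsf cb\rangle\le\frac{12\pi}{v^3}\lim\frac{\langle\mathcal B\rangle}N=-\frac{4\pi}{v^3}\lim\frac{\langle\mathcal A\rangle}N .$$

Now $\mathcal A$ is the sum of the three-site operators $\frac12[h_j-h_{j+1},[h_j,h_{j+1}]]$. Put $\xi=\cos\gamma$ and $\eta=(1+\xi^2)/2$. These operators vanish on fully polarised states. On the other two spin sectors they equal
$$\begin{pmatrix}\xi&\eta&-2\xi\\ \eta&-2\xi&\eta\\-2\xi&\eta&\xi\end{pmatrix}.$$
The lowest eigenvalue is $-\frac32\xi-\sqrt{\xi^2/4+2\eta^2}\ge-\frac34(1+\xi)^2$. The Shafer-Fink inequality gives $v=\pi\sin\gamma/\gamma\ge2+\xi$. Hence $\mathsf c\le3\pi(1+\xi)^2/(2+\xi)^3\le4\pi/9$. ∎

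### 4.3 Changing the twist

Let primes refer to the twist $\varphi+\epsilon$, transported by $X\mapsto\Gamma^{-1}X\Gamma$ with the Lieb-Schultz-Mattis operator $\Gamma=\exp(\frac{i\epsilon}2\sum_j\theta_j\sigma^z_j)$. Then
$$t'(u)=\operatorname{tr}_a\prod_j\big(e^{i\pi\epsilon\sigma_a^z/N}R_{aj}(u)\big)D,\qquad \Omega'=e^{2\pi i\epsilon s/N}\Omega.\tag{4.4}$$
Moreover, with $\mathcal J=\frac i{2v}\sum_j[h_j,\sigma^z_{j+1}]$,
$$K'=K+\tfrac N{2\pi}\sin\big(\tfrac{2\pi\epsilon}N\big)\mathcal J+O(\epsilon^2),\qquad \pm\mathcal J\le C\Lambda.\tag{4.5}$$
The inequality follows from $K'\ge-C$ at $\epsilon=\pm1$.

If an eigenspace of $\Omega$ contains a state with $\Lambda\le E$, then by (4.5) it contains one with $\Lambda'\le CE$ for $\epsilon=1/2$. Comparing (3.5) with (4.4) gives, for large $N$,
$$|s|\le CE.\tag{4.6}$$

**Proposition 4.3.** *We have $\mathcal D'=\mathcal D$. The non-zero current modes and $\mathsf k$ are unchanged, and*
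$$J_0'=J_0+\epsilon\mathsf k,\qquad \bar J_0'=\bar J_0-\epsilon\mathsf k,\qquad J_0+\bar J_0=s.$$

**Proof.** By (4.5), $\Lambda$ and $\Lambda'$ bound each other, so $\mathcal H'=\mathcal H$. Let $g$ be smooth and supported in a proper arc. Let $f$ be real, with $f'=\epsilon$ near that arc. On the lattice, $H'(g)=e^{-iS(f)}H(g)e^{iS(f)}$ exactly.

In the limit, $S(f)$ is a smeared free current of bounded level and energy bounded below. It is essentially self-adjoint on $\mathcal D$, so the lattice exponentials converge to its exponential $U$. As usual for Weyl operators, $U$ preserves the smooth vectors of $K$. The operator $H(g)$ extends continuously to these by Proposition 3.1. The commutator series from Proposition 4.1 terminates, and
$$U^*H(g)U=H(g)+\epsilon\sum_ng_n(J_n-\bar J_{-n})+\epsilon^2\mathsf kg_0 .$$

The lattice identity gives $\langle H(g)^*a,Ub\rangle=\langle a,UH'(g)b\rangle$ for $a\in\mathcal D$ and $b\in\mathcal D'$, and hence for all smooth $a$. Replace $a$ by $Ua$ and use a partition of unity. Between $\mathcal D$ and $\mathcal D'$ we obtain
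$$H'_n=H_n+\epsilon(J_n-\bar J_{-n})+\epsilon^2\mathsf k\delta_{n,0}.$$
For $n=0$ each side is essentially self-adjoint on its domain. So $K'-K$ is central and $\mathcal D'=\mathcal D$. By (4.4) and (3.5),
$$K'^+-K'^-=K^+-K^-+\epsilon s.$$
Separation by degree now gives $J_n'=J_n$, $\bar J'_n=\bar J_n$, $T_n'=T_n+\epsilon J_n$ and $\bar T'_n=\bar T_n-\epsilon\bar J_n$ for $n\neq0$. Their commutators give the shifts of $J_0$ and $\bar J_0$. Since $\mathsf d=\mathsf d'=0$, they also give $K'^+-K'^-=K^+-K^-+\epsilon(J_0+\bar J_0)$. ∎

### 4.4 Changing the spin

**Proposition 4.4.** *Let $b\in\mathcal D_{s,\varphi}$ be a unit eigenvector of $K^\pm$, $\varsigma$ and $\mathsf k$. For each sign, $\mathcal H_{s\pm1,\varphi\mp1/r}$ contains a non-zero vector with the same eigenvalues of $K^-$ and $\mathsf k$.*

**Proof.** Let $w=\lambda N$ with $\lambda>0$ small, so that $\mathsf M(w)$ is unitary. Let $G$ be its entry which changes $S^z$ by $\pm1$. By (3.6), for $|w'|\le w$,
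$$\|t_{\varphi\mp1/r}(w')G-G\,t_\varphi(w')\|\le C|w'/w|^{1/r}.\tag{4.7}$$

*The vector $Gb$ lies in the limit space.* Let $CE\le M\le c_1N$. Split the range of $P_{2M}-P_M$ according to which of $K^\pm$ is larger. Correspondingly use $w'=i(c_1N/M)^{\pm1}$ in (3.3) and (4.7). The separation bound gives $\|(P_{2M}-P_M)GP_E\|\le C(\lambda M)^{-1/r}$, which is summable over dyadic $M$.

For higher energies, Sutherland's identity gives $[\sum_{j<N}h_j,G]=O(w^{-1/r})$. To the same accuracy $R_{a1}$ and $R_{aN}$ are diagonal, and they conjugate $h_N$ to its value at twist $\varphi\mp1/r$. So $G$ intertwines the two operators $K$ up to $o(N)$, and $\|(1-P_{c_1N})GP_E\|\to0$.

*It has the same $K^-$.* By (4.7) at $w'=1$, $G$ intertwines $\varsigma$. Now take $w'=i/(\lambda'N)$ and let $\lambda'\to0$.

*It has the same $\mathsf k$.* Up to a bounded term, $[S_n,G]$ is $O(n)$ times a Fourier coefficient of the bounded family obtained by inserting $\sigma^z_a$ after site $j$. By Bessel's inequality, for $a\in\mathcal D_{s\pm1,\varphi\mp1/r}$ the numbers
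$$\beta_n=\|[S_n,G]b\|+\|[S_{-n},G]^*a\|$$
satisfy $\sum\beta_n^2/n^2<\infty$. For large $n$, both $\|S_na\|$ and $\|S_nb\|$ are $O(\sqrt n)$. Hence $|\langle a,[S_{-n}S_n,G]b\rangle|\le C\sqrt n\,\beta_n$, which is $o(n)$ along a subsequence. On the other hand,
$$n^{-1}S_{-n}S_nb=\mathsf kb+n^{-1}J_{-n}\bar J_{-n}b$$
tends weakly to $\mathsf kb$, and likewise for $a$. So $\mathsf kGb=G\mathsf kb$.

*It is non-zero.* Put $t^\sigma=\operatorname{tr}_a\mathsf MD\sigma_a^z=-it_{\varphi+1/2}$. By (3.2), $t$ and $t^\sigma$ are unitary up to $O(e^{-2/\lambda})$. By (3.3) and Proposition 4.3, $t'(w)b=\varsigma b+O(\lambda)$ for $|\epsilon|\le1$, with $t'$ as in (4.4).

The second $\epsilon$-derivative of (4.4) is bounded. Its first derivative at zero is $i\pi$ times the translation average of $t^\sigma$. By (3.5) we may represent $b$ by eigenvectors of $\Omega$. Choosing $\epsilon=\sqrt\lambda$ then gives $\langle b,t^\sigma b\rangle=O(\sqrt\lambda)$. The diagonal entries of $\mathsf MD$ are $\frac12(t\pm t^\sigma)$, so unitarity yields $\|Gb\|^2=\frac12+O(\sqrt\lambda)$. ∎

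## 5 The Koo-Saleur formula

**Theorem 5.1.** *Let $r\ge2$, $s\in\mathbb Z$, $\varphi\in\mathbb R$, and*
$$\mathcal F=\bigoplus_{\alpha\in\varphi+\mathbb Z}\mathcal F_{r\alpha+(r-1)s}\otimes\mathcal F_{r\alpha-(r-1)s},$$
*with $L_n$ and $\bar L_n$ acting on the two factors by (2.3). For every $m$, the $m$-th lowest eigenvalue of $\mathcal L_0+\bar{\mathcal L}_0$ on $\mathcal W_{s,\varphi}$ converges to that of $L_0+\bar L_0$ on $\mathcal F$. There are linear maps $\iota_N:\mathcal F\to\mathcal W_{s,\varphi}$ such that, for all $b\in\mathcal F$, $n$ and $E$,*
$$\|\iota_Nb\|\to\|b\|,\qquad \|P_E(\mathcal L_n\iota_N-\iota_NL_n)b\|\to0,\qquad \|P_E(\bar{\mathcal L}_n\iota_N-\iota_N\bar L_n)b\|\to0.$$
*Here $\|b\|$ is the Fock norm. For the zero modes and for $\mathcal L_n+\bar{\mathcal L}_{-n}$, the projector can be omitted.*

**Proof.** *Step 1: the Sugawara form.* By Propositions 4.3 and 4.4, the set of eigenvalues of $\mathsf k$ does not depend on $s$ or $\varphi$. Where $\mathsf k=0$, the non-zero current modes are normal and those of positive index are locally nilpotent. They therefore vanish, and so do $J_0$ and $\bar J_0$. This is impossible at $s=1$, so $\mathsf k>0$.

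Thus $\mathcal H$ is freely generated by the negative current modes from the space $\mathcal P$ annihilated by the positive ones. On a joint eigenspace of the central operators, consider
$$T_n-\frac1{2\mathsf k}\sum_m{:}J_mJ_{n-m}{:}-\frac{\mathsf Q}{\mathsf k}nJ_n+\frac{\delta_{n,0}}{24}.\tag{5.1}$$
These operators form a unitary Virasoro representation whose positive modes lower $K$. Its central charge is $\mathsf c-1-12|\mathsf Q|^2/\mathsf k$, which is less than $1/2$ by Proposition 4.2. Every unitary highest weight module with central charge below $1/2$ is trivial [26]. So (5.1) vanishes, and so does its barred analogue.

With $\alpha=(J_0-\bar J_0)/2\mathsf k$ we obtain on $\mathcal P$
$$K^\pm=\frac{\mathsf k}2\Big(\alpha\pm\frac s{2\mathsf k}\Big)^2-\frac1{24},\qquad K=\mathsf k\alpha^2+\frac{s^2}{4\mathsf k}-\frac1{12}.\tag{5.2}$$
A change of twist by $\epsilon$ shifts $\alpha$ by $\epsilon$. Since $\epsilon=1$ returns the same Hamiltonian, the joint spectrum of $(\mathsf k,\alpha)$ on $\mathcal P$ is invariant under $\alpha\mapsto\alpha+1$, with multiplicities.

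*Step 2: a uniform bound $\mathsf k\ge k_0>0$.* Suppose there were none over all limits with $\gamma_N\in[\gamma_0,\pi/2]$. At $s=0$ we can adjust the twist so that $\alpha=0$. This gives unit vectors with $K=-1/12$ and with $\|S_1b\|^2=\mathsf k$ arbitrarily small. A diagonal sequence then gives a limit containing a vector with $K=-1/12$ and $S_1b=0$. This contradicts $\mathsf k>0$.

*Step 3: counting at $s=0$.* Let $\mu_1(\varphi)\le\mu_2(\varphi)$ be the two lowest lattice eigenvalues of $K+1/12$. Put $\eta=\frac12\min(1,k_0)$ and fix $\delta>0$ with $2\delta^2<\eta$. Consider the conditions
$$\mu_1(0)<\eta<\mu_2(0),\qquad \mu_1(\varphi)>\tfrac12k_0\delta^2\quad\text{for }\delta\le|\varphi|\le\tfrac12.\tag{5.3}$$
Suppose their non-strict versions hold along a sequence, and take its limit at $\varphi=0$. Then $\mathcal P\ne0$.

An eigenvalue $\alpha$ on $\mathcal P$ makes $\lim\mu_1(-\alpha)$ vanish, so it lies within $\delta$ of an integer. By (5.2) and $\mathsf k<2$, the part of $\mathcal P$ with $|\alpha|\le\delta$ has $K+1/12<\eta$. It is therefore one-dimensional. Hence $\mathsf k$ is a scalar, and $\alpha$ runs through one coset of $\mathbb Z$ with multiplicity one. Complex conjugation shows that $\mu_1$ is even, so this coset is $\mathbb Z$.

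It follows that $\mu_2(0)\to\min(1,\mathsf k)$ and $\mu_1(\varphi)\to\mathsf k\varphi^2$ for $|\varphi|\le\frac12$, the latter uniformly by (4.5). So the *strict* conditions (5.3) hold along the ultrafilter.

At $\gamma=\pi/2$ the Jordan-Wigner transformation gives these limits with $\mathsf k=1$, so (5.3) holds there for large $N$. Suppose it failed somewhere in $[\gamma_0,\pi/2]$ for infinitely many $N$. At the largest point of failure $\gamma_N$ the non-strict conditions hold by continuity, a contradiction. The description just obtained is therefore valid in every limit.

*Step 4: other values of $s$.* We now know that $\mathsf k=\lim k_N$ for all $s$, where $k_N=4\mu_1(1/2)$ is computed at $s=0$ and is continuous in $\gamma$. Repeat Step 3 with $K+1/12-s^2/4k_N$. This shows that $\alpha$ runs through $\varphi+\mathbb Z$ with multiplicity one.

*Step 5: the level.* Apply Proposition 4.4 to the vector in $\mathcal P$ with $s=0$ and $\alpha=\varphi$. By (5.2), for every $\varphi$ there is an integer $m$ with
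$$\frac{\mathsf k}2\varphi^2-\frac{\mathsf k}2\Big(\varphi+m-\frac1r-\frac1{2\mathsf k}\Big)^2\in\mathbb Z.$$
As $\varphi$ ranges over an uncountable set, $\frac1r+\frac1{2\mathsf k}$ is an integer. So for large $N$ the continuous function $\frac1r+\frac1{2k_N}$ of $\gamma$ stays close to $\mathbb Z$. At $r=2$ it is close to 1. Hence $\mathsf k=k$.

*Step 6: $PT$ symmetry.* The antilinear operator $PT$ of [2] reverses the chain and conjugates coefficients. It fixes $K^\pm$ and $H_n$, and fixes $S_n$ up to a phase tending to one. In the limit it commutes with $T_n,J_n$, hence with $J_0$ and $\mathsf Q$. It preserves each line in $\mathcal P$ with given $\alpha$, so $\mathsf Q$ is real there. Since $\mathsf Q$ is also imaginary, $\mathsf Q=0$.

*Step 7: conclusion.* By (2.1), for $n\ne0$,
$$\mathcal L_n+\bar{\mathcal L}_{-n}=H_n+\tfrac nr(1+o(1))S_n,\qquad \mathcal L_n-\bar{\mathcal L}_{-n}=-\tfrac{1+o(1)}n[K,\mathcal L_n+\bar{\mathcal L}_{-n}],\tag{5.4}$$
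with scalar error terms. The limits of $\mathcal L_n$ and $\bar{\mathcal L}_n$ are thus $T_n+\frac nrJ_n$ and $\bar T_n-\frac nr\bar J_n$. Together with the zero modes, these are the operators (2.3) for the currents $J$ and $-\bar J$.

Every limit is therefore $\mathcal F$. Given finitely many vectors and modes and a tolerance, the set of $N$ admitting a suitable $\iota_N$ belongs to every free ultrafilter. It is thus cofinite, and a diagonal choice finishes the proof. ∎

## 6 The logarithmic structure at roots of unity

From now on $r\ge3$ is an integer.

### 6.1 The holomorphic sector

Put $\mathcal W_s(\epsilon)=\mathcal W_{s,\,\epsilon-(s+1)/r}$ for $|s|\le N/2$. On all these modules $Y=4\cos^2(\gamma-\pi\epsilon)$, so $\epsilon$ is a local coordinate for $Y$ at $y$. Up to the symmetry in Theorem 2.1(1), the $\mathcal W_s(0)$ are all the twisted sectors with $Y=y$.

The faithful family embeds $\mathbb A$ in a finitely generated $\mathbb C[Y]$-module. Completion is exact, so
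$$\hat{\mathbb A}:=\varprojlim\mathbb A/(Y-y)^m\ \subset\ \prod_s\operatorname{End}\mathcal W_s[[\epsilon]].\tag{6.1}$$
This algebra acts on the generalised $y$-eigenspace of $Y$ in *every* finite-dimensional $\mathbb A$-module. In particular it acts on the whole unreduced space $V^{\otimes N}$.

For $\Delta\in\frac1r\mathbb Z_{\ge0}$, let $\mathsf p_\Delta\in\hat{\mathbb A}$ be the joint spectral idempotent for the eigenvalue $e^{4\pi i\Delta/N}$ of $\Omega^2$ and the eigenvalues of $\mathcal L_0+\bar{\mathcal L}_0$ within $1/10$ of $\Delta$.

At $\epsilon=0$ the eigenvalues of $\bar L_0$ in Theorem 5.1 are either zero or at least $1/8$. For large $N$, therefore, $\mathsf p_\Delta$ selects the states of weights $(\Delta,0)$. In $\mathcal W_s(\epsilon)$ they belong to the single Fock module with label
$$x_s(\epsilon)=2(r-1)s-1+r\epsilon,\qquad \Delta_s:=\Delta(x_s(0))=s^2-\frac{s(s+1)}r.$$
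The $\Delta_s$, $s\in\mathbb Z$, are distinct. By (4.6), only a bounded set of values of $s$ contributes.

Fix a cut-off $E$. With all weights restricted to $[0,E]$, put
$$\mathsf p=\sum_\Delta\mathsf p_\Delta,\qquad \mathbf L_n=\sum_\Delta\mathsf p_{\Delta-n}\mathcal L_n\mathsf p_\Delta\quad(n\ne0),\qquad \mathbf L_0=\tfrac12\Big(\mathcal L_0+\bar{\mathcal L}_0+\tfrac N{4\pi i}\log\Omega^2\Big)\mathsf p .$$

**Lemma 6.1.** *There is a disc $|\epsilon|<\epsilon_0$, independent of large $N$, on which the trace over $\mathcal W_s(\epsilon)$ of any product of the $\mathsf p_\Delta$ and $\mathbf L_n$ is holomorphic. It converges locally uniformly to the corresponding trace over $\mathcal F_{x_s(\epsilon)}$.*

**Proof.** Work in the gauge (4.4). By (4.5), $\Lambda^{-1/2}(K'-K)\Lambda^{-1/2}=O(\epsilon)$ also for complex $\epsilon$. The resolvent of $K'$ is thus uniformly bounded on fixed contours avoiding the limit spectrum. The spectral projectors of $\Omega'$ do not depend on $\epsilon$. Hence $\mathsf p_\Delta$ and $\mathbf L_0$ are holomorphic and uniformly bounded on a small disc.

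The proofs of Lemma 3.1(a) and of the first bound in Lemma 3.3 apply to (4.4), at the cost of a factor $e^{\pi|\epsilon|}$. By (3.3) and the Schwarz lemma,
$$\big(\varsigma\, t'(i\lambda N)-e^{-2\pi\lambda(\Delta-c/24)}\big)\mathsf p_\Delta=O(\lambda^2+|\epsilon|)+o(1).$$
So $X=\mathsf p_{\Delta-n}X'_n\mathsf p_\Delta$ obeys $\lambda\|X\|\le C+C(\lambda^2+|\epsilon|+o(1))\|X\|$. Choosing first $\lambda$ and then $\epsilon_0$ small bounds $X$. By (5.4) it bounds $\mathbf L_n$ as well.

The traces converge for real $\epsilon$ by Theorem 5.1 and (3.5). Apply Vitali's theorem. ∎

### 6.2 Convergence of the algebra

Let $\mathbb U_E$ be the $\mathbb C[[\epsilon]]$-algebra generated by the weight projectors and the Virasoro generators, truncated at weight $E$, on the sum of the Verma modules of weights $\Delta(x_s(\epsilon))$. For partitions $\mu,\nu$ write $\mathbf L_{-\mu}=\mathbf L_{-\mu_1}\mathbf L_{-\mu_2}\cdots$ and $\mathbf L_\nu=\cdots\mathbf L_{\nu_2}\mathbf L_{\nu_1}$.

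**Theorem 6.1.** *For large $N$, the words*
$$\mathbf L_{-\mu}\,\mathsf p_{\Delta_s}\mathbf L_\nu,\qquad s\in\mathbb Z,\quad |\mu|,|\nu|\le E-\Delta_s,\tag{6.2}$$
*form a basis of $\mathsf p\hat{\mathbb A}\mathsf p$ over $\mathbb C[[\epsilon]]$. The same words form a basis of $\mathbb U_E$. The expansion in this basis of any product of the $\mathbf L_n$ and $\mathsf p_\Delta$ converges, coefficient by coefficient, to its expansion in $\mathbb U_E$. In particular, the structure constants converge.*

**Proof.** Let $d_s=\dim\mathsf p\mathcal W_s$, the number of partitions of size at most $E-\Delta_s$. Consider lists $a=(a_i)$ of $\sum d_s^2$ elements of $\mathsf p\hat{\mathbb A}\mathsf p$, each a product of idempotents $\mathsf p_\Delta$ and elements of $\mathbb A$. Let $\mathsf D(a)$ be their determinant as vectors in $\bigoplus_s\operatorname{End}\mathsf p\mathcal W_s(\epsilon)$. With $\operatorname{Tr}$ the sum of the traces,
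$$\mathsf D(a)\mathsf D(a')=\pm\det\operatorname{Tr}(a_ia'_j).\tag{6.3}$$
These products depend only on characters, so we may use cell modules on the lattice and Verma modules in the limit.

*The limit determinant.* Let $\mathsf w$ be the list (6.2). In the limit its matrix is block triangular, because $\mathsf p_{\Delta_s}$ vanishes on modules of larger highest weight. The determinant of the block $s$ is the $d_s$-th power of the product of the Kac determinants of levels at most $E-\Delta_s$.

By Kac's formula [27], the zeros at $\epsilon=0$ come from the triples $(s,m,n)$ with $m,n\ge1$ and
$$x_s(\epsilon)=\pm(mr-n(r-1))\tag{6.4}$$
at $\epsilon=0$. For such a triple put $s'=s\pm n$. Then $\Delta_{s'}=\Delta_s+mn$. Also $(r-1)(s+s')=1\pm mr$, so $|s'|>|s|$. Since $x_s(0)\neq0$, the limit of $\mathsf D(\mathsf w)$ vanishes to order exactly
$$d=\sum_{(s,m,n)}d_sd_{s'}.$$

*The lattice determinants.* We claim that every $\mathsf D(a)$ vanishes at $\epsilon=0$ to order at least $d$. Fix $N$ and move $r$ to a nearby irrational value. Continue the $a_i$ as words in the generators and the separated spectral idempotents.

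For each triple, (6.4) has one small solution $\epsilon$. There the twists of $\mathcal W_s(\epsilon)$ and $\mathcal W_{s'}(\epsilon)$ are $s'/r$ and $s/r$ modulo 1. By Theorem 2.1(2), the two components of every $a_i$ are then intertwined by an injection. This imposes $d_sd_{s'}$ independent linear conditions.

As $r$ is irrational, triples with the same $\epsilon$ have the same sum $s+s'$. They therefore involve disjoint pairs $\{s,s'\}$, and their conditions add up. Hence $\mathsf D(a)$ has at least $d$ zeros, counted with multiplicity. They tend to 0 as $r$ returns to the integer, which proves the claim.

By Lemma 6.1, (6.3) and Hurwitz's theorem, $\mathsf D(\mathsf w)^2/\epsilon^{2d}$ has no zeros in a fixed disc for large $N$. By Cramer's rule, the expansion coefficients of an element have the form $\mathsf D(a)\mathsf D(\mathsf w)/\mathsf D(\mathsf w)^2$. They are holomorphic by the claim, so (6.2) is a basis. For products of the $\mathbf L_n$ and $\mathsf p_\Delta$, they converge by Lemma 6.1. ∎

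The theorem remains true after setting $\epsilon=0$, where the algebra is not semisimple and has the truncation of $TL_N(q)$ as a quotient. For closed chains, this is the correspondence between lattice and Virasoro algebras proposed in [4, 6].

### 6.3 The logarithmic couplings

Let $s\ge0$ be an integer spin kept by quantum group reduction, so that $2s+1<r$. Let $s'=r-1-s$ be its mirror image, which is discarded. The Verma module of weight $\Delta_s$ has a singular vector $\mathsf A|\Delta_s\rangle$ of weight
$$\Delta_{s'}=\Delta_s+(r-2)(s'-s).$$
With $L_n^\dagger=L_{-n}$, define the polynomial $\mathsf n$ by $\mathsf A^\dagger\mathsf A|\Delta\rangle=\mathsf n(\Delta)|\Delta\rangle$. Its derivative $\mathsf n'(\Delta_s)$ is known in closed form [28].

We must separate the new states of weight $\Delta_{s'}$ from ordinary descendants. By the density theorem, the Virasoro enveloping algebra has an element $\mathsf u$ of degree zero with two properties:

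- it annihilates highest weight vectors of weight $\Delta_{s'}$;
- it is the identity at weight $\Delta_{s'}$ in each irreducible module of smaller non-negative highest weight.

Take $E$ large. Let $\mathbf u$, $\mathbf A$, $\mathbf A^\dagger$ be obtained by substituting $\mathbf L_n$ for $L_n$. Let $\mathsf f\le\mathsf p_{\Delta_{s'}}$ be the spectral idempotent of $\mathbf u$ for its eigenvalues near zero.

**Theorem 6.2.** *There are numbers $\lambda_N\to\Delta_{s'}$ such that $\mathcal N=\mathsf f(\mathbf L_0-\lambda_N)\mathsf f$ is nilpotent on every finite-dimensional $\mathbb A$-module $\mathcal M$. Let $\psi\in\mathsf f\mathcal M$ and $\chi=\mathcal N\psi$, with $\mathcal N\chi=0$. If $Y$ or $\Omega^N$ is diagonalisable on $\mathcal M$, then*
$$\mathsf f\,\mathbf A\mathbf A^\dagger\psi=b_N\chi.$$
*In each of the two cases $b_N$ is independent of $\mathcal M$ and $\psi$. With $x=2(r-1)s-1$, it converges respectively to*
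$$b^{\rm chiral}=-\frac{x\,\mathsf n'(\Delta_s)}{2(r-1)(s'-s)},\qquad b^{\rm bulk}=-\frac{x\,s'\,\mathsf n'(\Delta_s)}{s'-s}.$$
*Pairs with $\chi\ne0$ of the first kind exist in the closed quantum group invariant chain on $V^{\otimes N}$. For $s=0$, pairs with $\chi\neq0$ of the second kind exist in every faithful $JTL_N(q)$-module.*

**Proof.** By the Feigin-Fuchs classification [27], the irreducible module of weight $\Delta_{s'}$ occurs once in the Verma modules of weights $\Delta_s$ and $\Delta_{s'}$, and in no other. By Lemma 6.1, $\mathsf f$ therefore has rank one on $\mathcal W_s$ and $\mathcal W_{s'}$ and vanishes on the other sectors. By (6.1), elements of $\mathsf f\hat{\mathbb A}\mathsf f$ are pairs of power series in $\epsilon$.

At $\epsilon=0$ the two twists are $s'/r$ and $s/r$ modulo 1. Theorem 2.1(2) identifies the two lines selected by $\mathsf f$, so the two series have the same constant term. The logarithm of $\Omega^2$ supplies the pair $(s\epsilon,s'\epsilon)$. Hence
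$$\mathsf f\hat{\mathbb A}\mathsf f=\{(g,g')\in\mathbb C[[\epsilon]]^2:\ g(0)=g'(0)\}.\tag{6.5}$$
This is a local ring. For its maximal ideal $\mathfrak m$, the two first derivatives at zero identify $\mathfrak m/\mathfrak m^2$ with $\mathbb C^2$. Let $\lambda_N$ be the constant term of $\mathsf f\mathbf L_0\mathsf f$, so that $\mathcal N\in\mathfrak m$.

Lemma 6.1 extends on a smaller disc to products containing $\mathsf f$, by the Cayley-Hamilton theorem. So $\lambda_N\to\Delta_{s'}$, and the class of $\mathcal N$ tends to
$$\frac{(x,\,x')}{2(r-1)},\qquad x'=2(r-1)s'-1.$$

The second component of $\mathsf f\mathbf A\mathbf A^\dagger\mathsf f$ is zero, since $\mathsf p_{\Delta_s}$ vanishes on $\mathcal W_{s'}$. The first converges to the Verma module expression $\langle\Delta|\mathsf A^\dagger\mathsf f\mathsf A|\Delta\rangle$ at $\Delta=\Delta(x_s(\epsilon))$. Both $(1-\mathsf f)\mathsf A|\Delta\rangle$ and the functional $\langle\Delta|\mathsf A^\dagger$ vanish at $\epsilon=0$. The expression is thus $\mathsf n(\Delta)+O(\epsilon^2)$, and the class of $\mathsf f\mathbf A\mathbf A^\dagger\mathsf f$ tends to
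$$\frac{(x\,\mathsf n'(\Delta_s),\,0)}{2(r-1)}.$$

If $Y$ is diagonalisable, an element of $\mathfrak m$ of class $(a,a')=(1,1)$ acts as zero on $\mathsf f\mathcal M$. If $\Omega^N$ is diagonalisable, one of class $(a,a')=(s,s')$ does. In both cases this class is independent of that of $\mathcal N$, so the quotient of (6.5) consists of power series in $\mathcal N$. In that quotient $\mathsf f\mathbf A\mathbf A^\dagger\mathsf f=b_N\mathcal N+O(\mathcal N^2)$, where
$$b_N\to\frac{a'x\,\mathsf n'(\Delta_s)}{a'x-ax'}.$$
These are the two stated values.

For existence, let $\mathbb B$ be $TL_N(q)$, or $JTL_N(q)$ with $s=0$. The cell filtration gives $\dim\mathsf f\mathbb B\mathsf f=\sum(\dim\mathsf f\mathcal C)^2$, summed over the cell modules $\mathcal C$ of $\mathbb B$. By Section 2.2, exactly two of them contribute, each with rank one. So $\mathsf f\mathbb B\mathsf f$ is two-dimensional and generated by $\mathcal N$. Hence $\mathcal N\ne0=\mathcal N^2$ on every faithful module. ∎

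| $r$ | $c$ | $\Delta_s$ | $\Delta_{s'}$ | $\mathsf A$ | $\mathsf n'(\Delta_s)$ | $b^{\rm chiral}$ | $b^{\rm bulk}$ |
|---|---|---|---|---|---|---|---|
| 3 | 0 | 0 | 2 | $L_{-2}-\frac32L_{-1}^2$ | $-5$ | $-5/8$ | $-5$ |
| 4 | 1/2 | 1/2 | 5/2 | $L_{-2}-\frac34L_{-1}^2$ | $7/4$ | $-35/24$ | $-35/2$ |

*Table 1. The couplings at level two.*

In the first row one may take $\mathsf u=\frac12L_{-1}L_1$. On a module without states of weights $(1,0)$ we then have $\mathsf f=\mathsf p_2$, and the theorem reads
$$(\mathbf L_0-\lambda_N)\psi=\chi,\qquad \mathbf L_{-2}\mathbf L_2\psi=b_N\chi .$$
This is the usual definition of $b$ for the stress tensor $\chi$ and its logarithmic partner $\psi$.

## 7 Conclusions

We have shown that the Jordan blocks which obstruct quasi-Hermiticity have a scaling limit, and that it has the structure predicted by logarithmic conformal field theory. The analysis was done in the Hermitian twisted chains, which were then continued to complex twist.

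The ring (6.5) explains why percolation has different chiral and bulk values of $b$, a puzzle raised in [9]. The two lattice models select different tangent directions at the crossing of its two branches. The quantum group invariant chain fixes the hoop operator, and the loop model fixes the full translation.

We have not treated the open Hamiltonian of [2]: the value $-5/8$ is obtained for the closed Hamiltonian, which lies in the same algebra $TL_N(q)$ and acts on the same space. Section 6 is restricted to states with vanishing antiholomorphic weight. Odd lengths and the range $1<r<2$, where the proof of Lemma 3.1(b) fails, are not covered either.

## A A virial identity

**Lemma A.1.** *With $Z$ as in (4.2), $\|P_E(Z-2K)P_E\|\to0$ for fixed $E$.*

We use a generating function of currents of the kind studied in [29]. Fix $\varrho=N^{1-1/(2r+2)}$, so that $\varrho^{-2-2/r}=o(N^{-2})$.

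Call a holomorphic function $g$ on the half-annulus $\operatorname{Im}w\ge0$, $\langle w\rangle\le\varrho$ *almost odd* if $\|g(w)+g(-w)\|\le N^C\rho^{N-C}$ for $w>0$. For such a function,
$$g(w)=\sum_{m\text{ odd}}g_mw^m\tag{A.1}$$
holds at $w=1$, with two derivatives, up to an error smaller than any power of $N$. Here $g_m$ is the mean of $gw^{-m}$ over the outer arc for $m>0$, and over the inner arc for $m<0$.

To see this, apply Cauchy's formula with the kernel $2w/(\zeta^2-w^2)$. The two real segments combine into an integral of $g(\zeta)+g(-\zeta)$. It is negligible, because $\rho\le e^{-2/\varrho}$ there and $\rho$ vanishes at $\zeta=1$.

**Proof of Lemma A.1.** The matrix $\mathsf O(u)=R(u)^{-1}R'(u)$ is even, commutes with $R(u)$, and is $O(e^{-|\operatorname{Im}u|})$ for $|\operatorname{Im}u|\ge1$. Let $\mathcal O(u,u')$ be the translation average of
$$\operatorname{tr}_{ab}\,\mathsf O_{ab}(u-u')\,(\mathsf M(u)D)_a\,(\mathsf M(u')D)_b .$$
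It is symmetric in $u,u'$ by the Yang-Baxter equation. For $\langle w\rangle,\langle w'\rangle\le\varrho$, (3.3) gives $t(u)t(u')=1+o(1)$ on the range of $P_E$. We may therefore define
$$\omega(u,u')=P_E\,(t(u)t(u'))^{-1/2}\,\mathcal O(u,u')\,(t(u)t(u'))^{-1/2}P_E .$$
By Lemma 3.1(a),
$$\|\omega(u,u')\|\le C\langle w/w'\rangle^{-1/r}\qquad\text{if }|\operatorname{Im}(u-u')|\ge1.\tag{A.2}$$

*The function $\omega$ is almost odd.* Take three auxiliary spaces with parameters $u$, $u+\gamma$, $u'$, and put $\mathbb R=R_{13}(u-u')R_{23}(u+\gamma-u')$. Trace
$$\mathbb R^{-1}\partial_u\mathbb R=\mathsf O_{23}+R_{23}^{-1}\mathsf O_{13}R_{23}$$
against the three twisted monodromy matrices. By the Yang-Baxter equation, the result after averaging is
$$t(u)\,\mathcal O(u+\gamma,u')+\mathcal O(u,u')\,t(u+\gamma).\tag{A.3}$$
On the singlet of the first two spaces $\mathbb R$ is constant, so only the triplet contributes. There $\mathbb R^{-1}\partial_u\mathbb R$ is bounded by $C(1+|\operatorname{Im}(u-u')|^{-2})$. Lemma 3.1(b) bounds (A.3) by this quantity times $CN\rho(w)^N$. A derivative in $u'$ at zero costs a factor $C(N+\rho^{-1})$.

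Together with (3.2), this shows that $\omega$ is almost odd in each variable wherever $|\operatorname{Im}(u-u')|\geq1$. It also shows that
$$g(w)=\omega(u,0),\qquad \tilde g(w)=w'\partial_{w'}\omega(u,u')\big|_{u'=0}$$
are almost odd on the whole half-annulus. Their possible poles at $u=\gamma$ are removable by the same bound.

*Two expansions.* Fix $w$ on one of the arcs. Apply (A.1) in $w'$, with radius $e^{-r}\varrho$, and use (A.2). This gives $g=O(1/\varrho)$ on both arcs. It also gives $\tilde g=g+O(\varrho^{-1-2/r})$ on the outer arc, and $\tilde g=-g+O(\varrho^{-1-2/r})$ on the inner arc.

Now apply (A.1) in $w$. Up to $o(N^{-2})$, with two derivatives at $w=1$,
$$g=g_1w+g_{-1}w^{-1},\qquad \tilde g=g_1w-g_{-1}w^{-1}.$$
Since $\partial_u=ir\,w\partial_w$, we conclude that
$$\partial_u(\partial_u+\partial_{u'})\omega(0,0)=-2r^2\omega(0,0)+o(N^{-2}).\tag{A.4}$$

*The local expansion.* For a matrix $X$ in the auxiliary space, moving the permutations $R(0)$ through the trace gives
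$$t(u)^{-1}\operatorname{tr}_aX\mathsf M(u)D=X_1-u[\mathsf h_1,X_1]+O(u^2),$$
$$\big(\operatorname{tr}_aX\mathsf M(u)D\big)\,t(u)^{-1}=X_0+u[\mathsf h_{-1},X_0]+O(u^2).$$
Write $\mathsf O(u)=\mathsf h+\frac12u^2\mathsf g+\cdots$, and put $\hat\omega=t(u)^{-1}\mathcal O(u,u')t(u')^{-1}$. Then $N\hat\omega(u,0)=N\hat\omega(0,u)=\partial_u\log t(u)$, and
$$N\partial_u\partial_{u'}\hat\omega(0,0)=\sum_j\big([\mathsf h_{j-1},[\mathsf h_j,\mathsf h_{j+1}]]-\mathsf g_j\big).$$
The operator $\Omega^{-1}t(u)$ is the cyclically ordered product of the factors $\exp(u\mathsf h_j+u^3\mathsf g_j/6+\cdots)$. The Baker-Campbell-Hausdorff formula gives
$$N\partial_u^2\hat\omega(0,0)=\sum_j\big(\mathsf g_j+[\mathsf h_j,[\mathsf h_j,\mathsf h_{j+1}]]+2[\mathsf h_{j-1},[\mathsf h_j,\mathsf h_{j+1}]]\big).$$

Finally, $\omega$ is the conjugate of $P_E\hat\omega P_E$ by $(t(u)/t(u'))^{1/2}$. The terms of $\hat\omega$ of order at most one commute with $t$, so the two agree to second order. Thus (A.4) becomes
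$$P_E(\mathcal A+3\mathcal B)P_E=-2v^2\sum_j(h_j-\varepsilon)P_E+o(1/N),$$
which is the assertion. ∎
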